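\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{plain}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\Prob}{\operatorname{Prob}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Stab}{\operatorname{Stab}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\AO}{\mathrm{(AO)}}\newcommand{\cJ}{\mathcal J}

\title{\bf Solid factors from cocompact lattices of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the von Neumann algebra of a cocompact lattice in a connected semisimple linear Lie group is solid if and only if the lattice does not contain $\Z\times\F_2$. In particular, division algebras of prime degree give solid $\rm II_1$ factors of lattices of arbitrarily large rank. The proof goes through a H\"older type weakening of Ozawa's condition (AO).
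\end{abstract}

\section{Introduction}

A finite von Neumann algebra is \textit{solid} if the relative commutant of every diffuse von Neumann subalgebra is injective. Ozawa \cite{Oz} proved that $L\Gamma$ is solid whenever $\Gamma$ is exact and satisfies condition (AO), that is, the left-right representation of $\Gamma\times\Gamma$ on $\ell^2\Gamma$ is tempered modulo compact operators. His theorem covers hyperbolic groups and, by work of Skandalis \cite{Sk}, lattices in simple Lie groups of rank one.

A subgroup isomorphic to $\Z\times\F_2$ is an evident obstruction to solidity. Many lattices of higher rank have no such subgroup, and one asks whether their von Neumann algebras are solid. The usual route to (AO) is bi-exactness \cite[Chapter 15]{BO}, and it is closed here: by results of Sako \cite{Sa}, no lattice in $\SL_n(\R)$, $n\geq3$, is bi-exact.

Let us recall some related results. Drimbe, Hoff and Ioana \cite{DHI} proved primeness for irreducible lattices in products of rank one groups. Boutonnet, Ioana and Peterson \cite{BIP} proved that lattices in noncompact semisimple Lie groups are properly proximal. Closest to our approach, Bassi and R\u adulescu \cite{BR} studied quasi-invariant measures for the left-right action on the Stone--\v Cech boundary of $\SL_3(\Z)$, and proved temperedness on part of this boundary. Recently, finite index bimodules over factors of property (T) lattices were classified in \cite{OAI}, and Wang \cite{Wa} constructed non-bi-exact groups with solid von Neumann algebras by means of wreath products.

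We answer the question for all cocompact lattices.

\begin{ThmA}\label{A}
Let $\Gamma$ be a cocompact lattice in a connected semisimple linear Lie group. Then $L\Gamma$ is solid if and only if $\Gamma$ has no subgroup isomorphic to $\Z\times\F_2$.
\end{ThmA}

\noindent{\bf Corollary.} \textit{Let $n$ be an odd prime and let $\Gamma<\SL_n(\R)$ be the group of elements of reduced norm one in an order of a central division algebra of degree $n$ over $\Q$. Then $L\Gamma$ is a solid $\rm II_1$ factor with property (T). In particular, all its non-injective subfactors are prime.}

\medskip
For $n\geq5$ these groups are measure equivalent to $\SL_n(\Z)$, which contains $\F_2\times\F_2$. So the arithmetic of $\Gamma$ has to enter the proof. We deduce Theorem \ref{A} from the following inequality. Here $J$ is the modular conjugation on $\ell^2\Gamma$ and $\|\cdot\|_{\rm ess}$ is the norm of the Calkin algebra. The case $\theta=1$ is condition (AO).

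\begin{ThmA}\label{B}
Let $\Gamma$ be as in Theorem \ref{A}, with no subgroup isomorphic to $\Z\times\F_2$. There is $\theta\in(0,1]$ such that for all finite families $a_i,b_i\in C^*_\lambda(\Gamma)$,
\[
\Big\|\sum_i a_iJb_iJ\Big\|_{\rm ess}\leq\Big(\sum_i\|a_i\|\|b_i\|\Big)^{1-\theta}\Big\|\sum_i a_i\otimes Jb_iJ\Big\|_{\min}^{\theta}.
\]
\end{ThmA}

Our main external tool is the subexponential decay theorem of Ma, Tiwari and Yu \cite{MTY}. It turns Theorem \ref{B} into a Schatten norm estimate for Koopman coefficients of measures on the boundary of $\Gamma$. In Section \ref{s3} we show that, at the cost of doubling the Schatten exponent, such a measure can be replaced by a convolution square. A boundary point of $\Gamma$ determines two parabolic subgroups and an isomorphism between their Levi factors. After convolving, this isomorphism is generically distributed. In Section \ref{s4} we prove that a quasi-invariant measure on a simple Lie group is atomic, or forces a reduction of the acting cocycle, or looks like Haar measure along a sequence of scales. The first two cases feed an induction, and the third gives temperedness. The induction is carried out in Section \ref{s5}.

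Several ideas are borrowed. The passage from coefficients to norms is that of Cowling, Haagerup and Howe \cite{CHH}, and the reduction of cocycles follows Zimmer \cite{Zi}. Tangent measure distributions and their mass transport identity are due to M\"orters and Preiss \cite{MP}; see also Hochman \cite{Ho}. That submodularity and linearity along the diagonal imply convexity is familiar from discrete convex analysis \cite{Mu}. The trichotomy of Section \ref{s4} is related in spirit to the product structure method of Einsiedler and Katok \cite{EK}, to the invariant line fields of Hochman and Rapaport \cite{HR}, and to the use of submodularity by B\'enard and He \cite{BH}.

Our argument does not cover nonuniform lattices, and it gives a small exponent $\theta$. This leaves the following question.

\medskip
\noindent{\bf Problem.} \textit{Can one take $\theta=1$ in Theorem \ref{B}? Are the factors in the Corollary strongly solid?}

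\section{Preliminaries}

Until Subsection \ref{pfB}, $\mathbf G$ is a connected semisimple $\Q$-anisotropic group, $G=\mathbf G(\R)^\circ$, and $\Gamma\subset G\cap\mathbf G(\Q)$ is a torsion free arithmetic subgroup which does not contain $\Z\times\F_2$. Thus $\Gamma$ is cocompact in $G$, and every connected $\Q$-subgroup of $\mathbf G$ or $\mathbf G\times\mathbf G$ is reductive \cite{Bo}. By the Tits alternative, \textit{the centralizer of each nontrivial element of $\Gamma$ is amenable}.

By a \textit{rational subgroup} we mean a group $G_i=\mathbf G_i(\R)^\circ$, where $\mathbf G_i$ is a connected $\Q$-subgroup of $\mathbf G$. Given two of them, we write $\Gamma_i=\Gamma\cap G_i$ and $\Lambda=\Gamma_1\times\Gamma_2$. The group $\Lambda$ acts on $\Gamma$ by $(g,h)x=gxh^{-1}$.

\subsection{Subexponential decay}

Fix a point $o$ in the symmetric space of $G$. Put $|g|=d(o,go)$ and $B_R=\{g\in\Gamma:|g|\leq R\}$.

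\begin{Thm}[{\cite[Theorem 1.3]{MTY}}]
There is a function $D(R)=e^{o(R)}$ such that $\|\lambda(a)\|\leq D(R)\|a\|_2$ for every $a\in\mathbb C[\Gamma]$ supported in $B_R$.
\end{Thm}

We regard $f\in\mathbb C[\Lambda]$ as a matrix with rows indexed by $\Gamma_1$ and columns by $\Gamma_2$, and denote its \textit{Schatten} norms by $\|f\|_p$. We also put
\[
\|f\|_\wedge=\inf\Big\{\sum_i\|\lambda(a_i)\|\|\lambda(b_i)\|:f=\sum_ia_i\otimes b_i\Big\}.
\]
This is a $*$-algebra norm which dominates $\|\lambda(f)\|$. If $f$ is supported in $B_R\times B_R$, then
\begin{equation}\label{norms}
\|f\|_1\leq\|f\|_\wedge\leq D(R)^2\|f\|_1,\qquad \|f\|_2\leq\|\lambda(f)\|\leq D(R)^2\|f\|_2 .
\end{equation}
For the first upper bound use the singular value decomposition. For the second use $\|\sum_g\lambda(g)\otimes T_g\|\leq\|\sum_g\|T_g\|\lambda(g)\|$ and apply the theorem twice.

\subsection{Nonsingular actions}\label{ns}

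A \textit{$\Lambda$-space} is a standard probability space $Z$ with a nonsingular action of $\Lambda$. Maps between such spaces are measurable and defined almost everywhere. We write $\pi_Z$ for the Koopman representation. We identify its nonnegative vectors with square roots $\sqrt\mu$ of finite absolutely continuous measures. Let $P$ be a minimal parabolic subgroup of $G$. The following facts are standard.
\begin{itemize}
\item The affinity $\langle\sqrt\mu,\sqrt{\mu'}\rangle$ does not decrease when the same Markov kernel is applied to $\mu$ and $\mu'$. So if $Z'$ is a factor of $Z$, then $\|\pi_Z(f)\|\leq\|\pi_{Z'}(f)\|$ for all $f\geq0$.
\item An equivariant map $z\mapsto m_z$ from $Z$ to $\Prob(K)$ defines a $\Lambda$-space $\widetilde Z=(Z\times K,\int\delta_z\otimes m_z\,dz)$, called a \textit{measure preserving extension} of $Z$. It maps equivariantly to $K$, and $\pi_Z\subset\pi_{\widetilde Z}$.
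\item If $Z$ maps equivariantly to $\Prob(G/P\times G/P)$, then the action is amenable and $\pi_Z$ is tempered, that is, weakly contained in the regular representation \cite{Zi,Ku}. This applies when $Z$ maps equivariantly to $\Prob((G_1\times G_2)/H)$ with $H$ closed and amenable.
\end{itemize}

\subsection{Algebraic subgroups of $\Gamma\times\Gamma$}

\begin{Lem}\label{sub}
Let $\Lambda'$ be the intersection of $\Lambda$ with a proper algebraic subgroup of $\mathbf G_1\times\mathbf G_2$. One of the following holds.
\begin{itemize}
\item[\rm(i)] $\Lambda'$ is amenable.
\item[\rm(ii)] Both coordinate projections are injective on $\Lambda'$.
\item[\rm(iii)] $\Lambda'$ contains $\Gamma_1'\times\Gamma_2'$ with finite index, where $\Gamma'_i=\Gamma\cap G_i'$ for rational subgroups $G'_i$ with $\dim G_1'+\dim G_2'<\dim G_1+\dim G_2$.
\end{itemize}
\end{Lem}
\begin{proof}
The identity component $\mathbf F$ of the Zariski closure of $\Lambda'$ is a reductive $\Q$-group, and $\Lambda'$ is commensurable with $\mathbf F(\Z)$. Write $\mathbf F$ as an almost direct product $\mathbf K_1\mathbf K_2\mathbf K_0$ of connected normal $\Q$-subgroups, where $\mathbf K_1=(\mathbf F\cap(\mathbf G\times1))^\circ$ and $\mathbf K_2=(\mathbf F\cap(1\times\mathbf G))^\circ$. Put $K_i=\Lambda'\cap\mathbf K_i$. Isogenies preserve arithmetic subgroups, so $K_1K_2K_0$ has finite index in $\Lambda'$.

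If $K_0$ is trivial we have (iii). If $K_1$ and $K_2$ are trivial we have (ii), because $\Gamma$ is torsion free. In the remaining case, note that both projections are injective on $K_0$ and that $K_i$ commutes with the $i$-th projection of $K_0$. Hence each of $K_0,K_1,K_2$ embeds in the centralizer of a nontrivial element of $\Gamma$, and (i) holds.
\end{proof}

\section{A weak form of condition (AO)}\label{s3}

\subsection{Condition $\AO_p$}

Throughout, $p$ is a positive even integer. Put $N_p(f)=\|f\|_\wedge^{1-2/p}\|\lambda(f)\|^{2/p}$. This quantity is submultiplicative, $*$-invariant and nonincreasing in $p^{-1}$.

\begin{Def}
A unitary representation $\pi$ of $\Lambda$ satisfies $\AO_p$ if $\|\pi(f)\|\leq N_p(f)$ for all $f\in\mathbb C[\Lambda]$. A $\Lambda$-space satisfies $\AO_p$ if its Koopman representation does.
\end{Def}

Thus $\AO_2$ is temperedness, and the condition gets weaker as $p$ grows. It passes to subrepresentations and direct sums. For a vector $\xi$ put $F_\xi(g,h)=\langle\pi(g,h)\xi,\xi\rangle$, and let $F^R_\xi$ be the restriction of this matrix to $B_R\times B_R$.

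\begin{Lem}\label{sch}
The following conditions are equivalent.
\begin{itemize}
\item[\rm(1)] $\pi$ satisfies $\AO_p$.
\item[\rm(2)] $\|F^R_\xi\|_p\leq D(R)^2(1+\log|B_R|)^{1/p}\|\xi\|^2$ for all $\xi$ and $R$.
\item[\rm(3)] $\|F^R_\xi\|_p\leq e^{o(R)}$ for each $\xi$ in some set whose translates span a dense subspace.
\end{itemize}
\end{Lem}
\begin{proof}
Assume (1), and let $s_1\geq s_2\geq\cdots$ be the singular values of $F_\xi^R$. Pairing with a suitable partial isometry of rank $k$ and using \eqref{norms}, we get $ks_k\leq D(R)^2k^{1-1/p}\|\xi\|^2$. This gives (2), and hence (3).

Assume (3). The bound also holds for the translates of the given vectors. Let $\xi$ be such a translate and put $f_n=(f^**f)^{*n}$. By H\"older's inequality and \eqref{norms},
\[
\langle\pi(f_n)\xi,\xi\rangle\leq e^{o(n)}\|f_n\|_1^{1-2/p}\|f_n\|_2^{2/p}\leq e^{o(n)}N_p(f)^{2n}.
\]
So the spectral projection of $\pi(f)^*\pi(f)$ for $(N_p(f)^2,\infty)$ kills a total set of vectors.
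\end{proof}

Since $p$ is even, $|F|\leq F'$ entrywise implies $\|F\|_p\leq\|F'\|_p$. We use this without comment. We also note that
\begin{equation}\label{pos}
\text{$Z$ satisfies $\AO_2$ as soon as $\|\pi_Z(f)\|\leq\|\lambda(f)\|$ for all $f\geq0$.}
\end{equation}
Indeed, for $\xi\geq0$ the choice $f=F^R_\xi$ gives $\|F^R_\xi\|_2\leq D(R)^2\|\xi\|^2$.

\subsection{Boundary spaces and their fusion}

\begin{Def}
A $\Lambda$-space $Z$ is a \textit{boundary space} if there is a $\Lambda$-equivariant unital positive map $E\colon\ell^\infty(\Gamma)\to L^\infty(Z)$ which vanishes on $c_0(\Gamma)$.
\end{Def}

This property passes to extensions, to invariant subsets and to subgroups. Using $x\mapsto x^{-1}$, we may interchange $\Gamma_1$ and $\Gamma_2$.

The formula
\[
\langle E_2(a),\omega\otimes\omega'\rangle=\omega'\Big(E\big(y\mapsto\omega(E(a(\cdot,y)))\big)\Big)\qquad(\omega,\omega'\in L^1(Z))
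\]
defines a $\Lambda\times\Lambda$-equivariant unital positive map $E_2\colon\ell^\infty(\Gamma\times\Gamma)\to L^\infty(Z\times Z)$. It kills every $a$ such that $a(\cdot,y)\in c_0(\Gamma)$ for all $y$.

\begin{Lem}\label{sq}
If $Z$ is a boundary space, then $\pi_Z\otimes\pi_Z$ is tempered.
\end{Lem}
\begin{proof}
Centralizers are amenable, so there is a conjugation equivariant map $m\colon\Gamma\setminus\{e\}\to\Prob(G/P)$. The map $(x,y)\mapsto m(xy^{-1})\otimes m(x^{-1}y)$ is defined off the diagonal and is $\Lambda$-equivariant. Composing with $E_2$ gives an equivariant map $Z\times Z\to\Prob(G/P\times G/P)$.
\end{proof}

Let $\Gamma_1\times\Gamma_2\times\Gamma_1$ act on $Z\times Z$ by $(g,h,k)(z,z')=((g,h)z,(k,h)z')$. The \textit{fusion} $Z^\sharp$ is the $\Gamma_1\times\Gamma_1$-space with $L^\infty(Z^\sharp)=L^\infty(Z\times Z)^{\Gamma_2}$. It is a boundary space: apply $E_2$ to the functions $(x,y)\mapsto a(xy^{-1})$.

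\begin{Pro}\label{fus}
Let $Z$ be a boundary space. If $Z^\sharp$ satisfies $\AO_p$, then $Z$ satisfies $\AO_{2p}$.
\end{Pro}
\begin{proof}
There is a constant $C$ such that for each $R\geq1$ there is a positive definite kernel $\kappa$ on $\Gamma$ with
\[
\tfrac12\,1_{B_R}(x^{-1}y)\leq\kappa(x,y)\leq1_{B_{CR}}(x^{-1}y).
\]
To see this, identify the symmetric space with the solvable part $AN$ of an Iwasawa decomposition. Let $O$ be the set of all $an$ with $|a|\leq C'R$ and $n\in a_0^RUa_0^{-R}$, where $U$ is a bounded neighbourhood of $e$ in $N$. If $C'$ is large and then $a_0\in A$ is sufficiently expanding on $N$, every $s\in AN$ with $|s|\leq R$ satisfies $\operatorname{vol}(sO\cap O)\geq\frac12\operatorname{vol}(O)$ for the left Haar measure. The diameter of $O$ is at most a constant times $R$. Put $\kappa(x,y)=\operatorname{vol}(xO\cap yO)/\operatorname{vol}(O)$, where $x,y$ stand for the points $xo,yo$ of $AN$.

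For $h\in\Gamma_2$ put $\kappa_h(x)=\kappa(x,xh)$. The operator $\sum_h\kappa_h\rho(h)$ on $\ell^2\Gamma$ is positive. Since $\Gamma_2$ is exact, its action on $\ell^\infty(\Gamma)$ is amenable, and the full crossed product acts faithfully on $\ell^2\Gamma$ \cite[Sections 4.3 and 5.1]{BO}. The map $E$ extends to a u.c.p.\ map on this crossed product. We draw two conclusions. First, the restriction of $\pi_Z$ to $\Gamma_2$ is tempered. Second, if $\pi$ denotes the Koopman representation on $L^2(Z\times Z)$, then
\[
T=\sum_{h\in\Gamma_2}(E(\kappa_h)\otimes1)\,\pi(e,h,e)
\]
is positive. It commutes with $L^\infty(Z^\sharp)$.

For $\alpha,\beta\in L^2(Z\times Z)$ let $[\alpha,\beta]\in L^1(Z^\sharp)$ be the functional $a\mapsto\langle a\alpha,\beta\rangle$. The form $[T\alpha,\beta]$ is positive semidefinite, so it satisfies the Cauchy--Schwarz inequality pointwise on $Z^\sharp$. For $\alpha\geq0$ put $\omega(\alpha)=\sum_{|h|\leq CR}[\pi(e,h,e)\alpha,\alpha]$. For $\alpha,\beta\geq0$ we obtain
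\[
\sum_{|h|\leq R}[\pi(e,h,e)\alpha,\beta]\leq2[T\alpha,\beta]\leq2\,\omega(\alpha)^{1/2}\omega(\beta)^{1/2}.
\]
The map $\omega$ is $\Gamma_1\times\Gamma_1$-equivariant. Given $\xi\in L^2(Z)_+$, put $\zeta=\xi\otimes\xi$ and $\eta=\omega(\zeta)^{1/2}\in L^2(Z^\sharp)$. Take $\alpha=\pi(g,e,k)\zeta$, $\beta=\zeta$ and integrate. This gives
\[
\sum_{|h|\leq R}F_\xi(g,h)F_\xi(k,h)\leq2F_\eta(g,k).
\]
Moreover $\|\eta\|^2=\sum_{|h|\leq CR}F_\xi(e,h)^2\leq D(CR)^2\|\xi\|^4$, because $\pi_Z|_{\Gamma_2}$ is tempered. By Lemma \ref{sch}, $\|F_\xi^R\|_{2p}^2\leq2\|F^R_\eta\|_p\leq e^{o(R)}$. Another application of that lemma finishes the proof.
\end{proof}

\section{Quasi-invariant measures on a simple Lie group}\label{s4}

In this section $\Lambda$ is any countable group, $S$ is a connected noncompact simple Lie group with trivial center, and $V$ is its Lie algebra, of dimension $d$. We fix a Euclidean norm on $V$ and write $V_r$ for the ball of radius $r$. We consider a $\Lambda$-space $Y=Y'\times S$, with measure $\nu=\int\delta_b\otimes\nu_b\,d\nu'(b)$ and action
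\[
\gamma(b,x)=(\gamma b,\;c_1(\gamma,b)\,x\,c_2(\gamma,b)^{-1}),
\]
where $c_1,c_2$ are cocycles. We use the Besicovitch differentiation theorem for Radon measures on Riemannian manifolds \cite[2.8--2.9]{Fe}.

\subsection{Tangent measures}

Let $\mathcal M$ be the space of Radon measures on $V$ with $0$ in their support, taken modulo positive scalars, with the topology induced by vague convergence. Fix a small ball $U$ around $0$ in $V$. For $z=(b,x)$ and $t\geq0$, let $m_{z,t}\in\mathcal M$ be the image of $\nu_b|_{\exp(U)x}$ under $\exp(v)x\mapsto e^tv$.

\begin{Thm}\label{tri}
There is a partition $Y=Y_a\sqcup Y_r\sqcup Y_f$ into invariant sets with the following properties.
\begin{itemize}
\item[\rm(a)] $\nu_b(\{x\})>0$ for almost every $(b,x)\in Y_a$.
\item[\rm(r)] There is a map from $Y_r$ to the probability measures on the set of proper nonzero subspaces of $V$, which is equivariant for $\Ad c_1$.
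\item[\rm(f)] There are $t_n\to\infty$ such that $m_{z,t_n}$ converges to Lebesgue measure for almost every $z\in Y_f$.
\end{itemize}
\end{Thm}

The proof is given in Subsection \ref{pftri}. We begin with the limit distribution of $m_{z,t}$. For $r\leq R$ and all $t$ we have
\begin{equation}\label{dbl}
\int\frac{m_{z,t}(V_R)}{m_{z,t}(V_r)}\,d\nu(z)\leq C(R/r)^d .
\end{equation}
If $e^{-t}V_r\supset U$ the integrand is $1$. Otherwise, partition $S$ into cells comparable to balls of radius $re^{-t}$ for a right invariant metric, so small that the denominator is at least the mass of the cell of $x$. The integral over $x$ is then at most the sum of the masses of the enlarged cells, and these overlap at most $C(R/r)^d$ times.

By \eqref{dbl} the laws of $m_{z,t}$ are tight. So there are $T_n\to\infty$ and $\PP_z\in\Prob(\mathcal M)$ such that
\[
\frac1{T_n}\int_0^{T_n}\delta_{m_{z,t}}\,dt\longrightarrow\PP_z
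\]
when tested against $L^1(\nu)\otimes C_b(\mathcal M)$. Write $m^v=m(\cdot+v)$.

\begin{Lem}\label{tan}
For almost every $z$ the following hold, where $\E$ is the expectation for $\PP_z$.
\begin{itemize}
\item[\rm(1)] $\PP_z$ is invariant under dilations, and $\E\sum_{k\geq0}2^{-k(d+1)}m(V_{2^k})/m(V_1)<\infty$.
\item[\rm(2)] $\PP_{\gamma z}=\Ad(c_1(\gamma,b))_*\PP_z$ for all $\gamma\in\Lambda$.
\item[\rm(3)] If $\Psi(m,v)\geq0$ is Borel and homogeneous of degree $-1$ in $m$, then
\[
\E\int\Psi(m,v)\,dm(v)=\E\int\Psi(m^v,-v)\,dm(v).
\]
\end{itemize}
\end{Lem}
\begin{proof}
Assertion (1) follows from the averaging in $t$ and from \eqref{dbl}.

In our coordinates $\gamma$ acts by the linear map $\Ad c_1(\gamma,b)$ and multiplies the measure by a Radon--Nikodym derivative. Almost every $x$ is a Lebesgue point of this derivative. Hence, after normalization, $m_{\gamma z,t}$ and $\Ad(c_1)_*m_{z,t}$ are asymptotically equal in total variation on each ball. This proves (2).

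For (3), fix $0\leq\chi\in C_c(V)$ with $\chi(0)>0$. It suffices to treat $\Psi=\Psi_0/m(\chi)$, where $\Psi_0$ is a bounded continuous function of $v$ and of the class of $m$, which vanishes unless $|v|\leq R$ and $m(V_{2R})\leq R\,m(\chi)$. Then both inner integrals are bounded continuous functions on $\mathcal M$. Let $a(b,x)$ be bounded and uniformly continuous in $x$. For $x'=\exp(e^{-t}v)x$, integrate $a(b,x)\Psi(m_{(b,x),t},v)$ against $d\nu_b(x)\,d\nu_b(x')\,d\nu'(b)$, using the unnormalized measures, and interchange $x$ and $x'$. This replaces $v$ by $-v$. By the Campbell--Hausdorff formula, $m_{(b,x'),t}$ differs from $(m_{(b,x),t})^v$ by a change of variables which tends to the identity locally uniformly. Averaging over $t\in[0,T_n]$ gives (3), integrated against $a$.
\end{proof}

\subsection{A convex entropy function}

Fix a law $\PP=\PP_z$ as in Lemma \ref{tan}. For a positive definite quadratic form $Q$ on $V$, let $y$ be a Gaussian vector independent of $m$, with density $\varphi$ proportional to $e^{-Q/2}$. Put
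\[
\Phi(Q)=-\E\log\Big(\frac1{m(V_1)}\int e^{-Q(v-y)/2}\,dm(v)\Big).
\]
By Lemma \ref{tan}(1), $\Phi$ is finite and continuous. If the same linear map is applied to $\PP$ and to $Q$, then $\Phi$ changes by a constant independent of $Q$. Applying this to dilations, we find $c\in\R$ with
\begin{equation}\label{lin}
\Phi(e^tQ)=\Phi(Q)+ct\qquad\text{for all $Q$ and $t$.}
\end{equation}

\begin{Lem}\label{subm}
Let $Q$ be positive definite and $Q_1,Q_2$ positive semidefinite. Then
\[
\Delta:=\Phi(Q+Q_1)+\Phi(Q+Q_2)-\Phi(Q)-\Phi(Q+Q_1+Q_2)\geq0 .
\]
If $\Delta=0$ and $V$ is the $Q$-orthogonal direct sum of $\ker Q_1$ and $\ker Q_2$, then $m$ is almost surely a product measure for this decomposition.
\end{Lem}
\begin{proof}
Let $\mu=\mu_{m,y}$ be the probability measure proportional to $\varphi(v-y)\,dm(v)$. For a Borel function $h\geq0$, apply Lemma \ref{tan}(3) to
\[
\Psi(m,v)=\int\varphi(y)\,h(\mu_{m,y})\frac{\varphi(v-y)}{(m*\varphi)(y)}\,dy .
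\]
After the substitution $y\mapsto y-v$ on the right hand side, it reads
\begin{equation}\label{bayes}
\E\,h(\mu)=\E\int h(\mu^v)\,d\mu(v).
\end{equation}

Let $\ell_1,\ell_2$ be independent centered Gaussian linear forms on $V$ with $\E\,\ell_j(v)^2=Q_j(v)$, and put $L_j=\exp(\ell_j-Q_j/2)$. Completing the square gives $\Phi(Q+Q_j)-\Phi(Q)=-\E\log\mu(L_j)$, and likewise for $Q_1+Q_2$ and $L_1L_2$. Thus $\Delta=\E\,h(\mu)$, where
\[
h(\mu)=\E_{\ell_1,\ell_2}\log\frac{\mu(L_1L_2)}{\mu(L_1)\mu(L_2)} .
\]
Now fix $\mu$ and let $v$ have law $\mu$. Then $\int h(\mu^v)\,d\mu(v)$ is the mutual information of the two observations $Q_j(v,\cdot)+\ell_j$, $j=1,2$. So $\Delta\geq0$ by \eqref{bayes}, which extends to integrable $h$.

If $\Delta=0$, these observations are independent for almost every $\mu$. Dividing characteristic functions by those of the Gaussian noise shows that the two components of $v$ are independent. Thus $\mu$ is a product, and so is $m$.
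\end{proof}

Realize the symmetric space $\mathcal X$ of $S$ as the $\Ad S$-orbit of the positive definite form given by a Cartan involution. Its geodesics are the curves $t\mapsto Q(e^{t\operatorname{ad}X}\cdot,\cdot)$, where $\operatorname{ad}X$ is symmetric for $Q$.

\begin{Pro}\label{cvx}
The function $\Phi$ is convex on $\mathcal X$. Its set of minima is empty or a complete totally geodesic submanifold. If $\Phi$ is constant on $\mathcal X$, then $\PP$ is carried by the Dirac mass $\delta_0$ and Lebesgue measure.
\end{Pro}
\begin{proof}
Fix linear coordinates on $V$ and put $f(a)=\Phi(\sum_ie^{a_i}v_i^2)$ for $a\in\R^d$. By Lemma \ref{subm},
\[
f(a\vee a')+f(a\wedge a')\leq f(a)+f(a'),
\]
and $f(a+t\mathbf1)=f(a)+ct$ by \eqref{lin}. After mollifying, $f_{ij}\leq0$ for $i\neq j$ and $\sum_jf_{ij}=0$. Hence $\sum_{i,j} f_{ij}w_iw_j=-\sum_{i<j}f_{ij}(w_i-w_j)^2\geq0$, and $f$ is convex. Every geodesic of $\mathcal X$ is a line $a+\R w$ in suitable coordinates, so $\Phi$ is convex on $\mathcal X$.

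Suppose that $\Phi$ is constant on a nontrivial geodesic segment, with midpoint $a$ and direction $w$ in such coordinates. The set
\[
N=\{u\in\R^d:f(a+u)+f(a-u)=2f(a)\}
\]
is convex, symmetric and invariant under adding constants. By submodularity it is stable under $u\mapsto|u|$. So $\R N$ is a vector sublattice containing $\mathbf1$ and $w$, and it contains the indicator $1_I$ of each level set $I$ of $w$. For small $t>0$ we get
\[
f(a+t1_I)+f(a+t1_{I^c})-f(a)-f(a+t\mathbf1)=0 .
\]
By Lemma \ref{subm}, $m$ is almost surely a product over the eigenspaces of $\operatorname{ad}X$, where $X$ generates the geodesic. Consequently $f(a+\sum_It_I1_I)$ is a sum of functions of the separate variables $t_I$. Each of them is affine by \eqref{lin}. So $\Phi$ is constant on the entire geodesic. This proves the second assertion.

Suppose finally that $\Phi$ is constant, and fix $Q\in\mathcal X$. By the last paragraph, almost surely the Hessian of
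\[
u\mapsto\log\int e^{Q(u,v)-Q(v)/2}\,dm(v)
\]
commutes with $\operatorname{ad}X$ for all $X$ in the noncompact part of the Cartan decomposition at $Q$. These $X$ generate $V$, which is simple, and the Hessian is symmetric. So it is scalar at every point, and since $d\geq2$ this scalar is constant. Therefore $m$ is $\delta_0$ or has the form $e^{\alpha Q(v)+Q(\beta,v)}dv$. Dilation invariance of $\PP$ forces $\alpha=0$ and $\beta=0$ almost surely.
\end{proof}

\subsection{Proof of Theorem \ref{tri}}\label{pftri}

Let $Y_a$ be the set where $\nu_b(\{x\})>0$. On its complement consider the functions $\Phi_z$ on $\mathcal X$. By Lemma \ref{tan}(2) they are equivariant up to additive constants. We distinguish four invariant sets. The first three will form $Y_r$.

Suppose that $\Phi_z$ has no minimum. Fix $Q_0\in\mathcal X$ and let $Q_n(z)$ minimize $\Phi_z+d(Q_0,\cdot)^2/n$. Then $Q_n(z)$ leaves every compact set. The minimizer is a $1$-Lipschitz function of $Q_0$ \cite[Section 2.2]{Ba}, so $Q_n(\gamma z)$ stays within bounded distance of $c_1(\gamma,b)Q_n(z)$. A weak$^*$ limit of the maps $z\mapsto\delta_{Q_n(z)}$ is therefore an equivariant map to $\Prob(\partial\mathcal X)$. Sending a boundary point to the Lie algebra of its stabilizer gives (r).

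Suppose that the set of minima is nonempty and proper. It is a complete totally geodesic submanifold, so the Lie algebra of its stabilizer is proper and nonzero. This gives (r) again.

In the remaining cases $\PP_z$ is carried by $\delta_0$ and Lebesgue measure. Suppose that $\PP_z(\{\delta_0\})>0$. Since $m_{z,t}$ has no atom at $0$, its normalized restriction to $V_1$ has an image $\vartheta_{z,t}$ on the projective space of $V$. Fix $\gamma$. If $t$ is large and $m_{z,t}$ is close to $\delta_0$, then replacing $V_1$ by $\Ad(c_1)^{-1}V_1$ changes this normalized restriction only slightly. By differentiation, $\vartheta_{\gamma z,t}$ is then close to $\Ad(c_1)_*\vartheta_{z,t}$ in total variation. Pass to a subsequence of $(T_n)$ along which the pair $(m_{z,t},\vartheta_{z,t})$ has a limit distribution. The expectation of $\vartheta$ conditioned on $m=\delta_0$ is an equivariant probability measure on lines, which gives (r).

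Let $Y_f$ be the set where $\PP_z$ is concentrated on Lebesgue measure. There $m_{z,t}$ converges to Lebesgue measure in probability on $Y_f\times[0,T_n]$. This gives (f).\qed

\medskip
Property (f) will be used through the next lemma.

\begin{Lem}\label{flat}
Let $Y_0'\subset Y'$ and $Y_0\subset Y'_0\times S$ be invariant sets, and suppose that $m_{z,t_n}$ converges to Lebesgue measure almost everywhere on $Y_0$, where $t_n\to\infty$. Let $Y_1$ be $Y_0'\times S$ with the measure class of $\nu'\otimes\mathrm{Haar}$. Then $\|\pi_{Y_0}(f)\|\leq\|\pi_{Y_1}(f)\|$ for all $f\geq0$.
\end{Lem}
\begin{proof}
For a probability density $k\in C_c(V)$, let $k_n$ be the image of $k(v)dv$ under $v\mapsto\exp(e^{-t_n}v)$. Let $\mu\ll\nu|_{Y_0}$ be a finite measure with fibers $\mu_b$. We claim that $\|k_n*\mu_b-k'_n*\mu_b\|\to0$ for almost every $b$ and any two such densities $k,k'$. This norm equals
\[
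\iint r_n(ux)\,d(k_n+k'_n)(u)\,d\mu_b(x),
\]
where $r_n\leq1$ is the density of $|k_n*\mu_b-k_n'*\mu_b|$ with respect to $k_n*\mu_b+k_n'*\mu_b$. By differentiation, the blow-ups of $\mu_b$ at $\mu_b$-almost every $x$ also converge to Lebesgue measure. For such $x$ we have $r_n(ux)\to0$, uniformly for $u$ in the support of $k_n+k_n'$. The claim follows by dominated convergence.

Let $k_n*\mu$ denote fiberwise convolution. Fiber by fiber, $\gamma(k_n*\mu)=k'_n*\gamma\mu$ with $k'=\Ad(c_1)_*k$. So $\|\gamma(k_n*\mu)-k_n*\gamma\mu\|\to0$. Since convolution does not decrease affinity,
\[
\liminf_n\big\langle\pi_{Y_1}(\gamma)\sqrt{k_n*\mu},\sqrt{k_n*\mu}\big\rangle\geq\big\langle\pi_{Y_0}(\gamma)\sqrt\mu,\sqrt\mu\big\rangle\qquad(\gamma\in\Lambda).
\]
Sum this against $f^**f$ and take the supremum over probability measures $\mu$.
\end{proof}

\section{Solidity of cocompact lattices}\label{s5}

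We return to $\Lambda=\Gamma_1\times\Gamma_2$. We will show that all boundary spaces satisfy $\AO_p$ for a single $p$. We use semialgebraic choice freely \cite[Chapter 6]{vdD}. In particular, a semialgebraic group action has a semialgebraic transversal. A measure on a semialgebraic manifold is called \textit{generic} if it vanishes on all semialgebraic subsets of smaller dimension.

\subsection{Levi data}

For a connected semialgebraic group $H$, let $S(H)$ be its quotient by the largest closed normal amenable subgroup. It is a product of noncompact simple Lie groups with trivial center.

\begin{Def}
A \textit{Levi datum} for a $\Lambda$-space $Z$ consists of connected semialgebraic subgroups $H_i\subset G_i$, surjections $\pi_i\colon H_i\to S$ which induce isomorphisms $S(H_i)\cong S$, and an equivariant map
\[
Z\to X=(G_1\times G_2)/H,\qquad H=\{(h_1,h_2):\pi_1(h_1)=\pi_2(h_2)\}.
\]
Its \textit{dimension} is $\dim S$. It is \textit{generic} if the image measure on $X$ is generic.
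\end{Def}

For $u\in G_i/H_i$ put $S_u=S(\Stab(u))$. A point of $X$ is a triple $(u,v,x)$, where $u\in G_1/H_1$, $v\in G_2/H_2$, and $x\colon S_v\to S_u$ is an isomorphism in a fixed inner class. Borel sections identify all the groups $S_u,S_v$ with $S$. Then $x\in S$, and $(g,h)$ acts by $x\mapsto c_1(g,u)\,x\,c_2(h,v)^{-1}$ for two cocycles $c_1,c_2$. If $\dim S=0$, then $H$ is amenable and $Z$ satisfies $\AO_2$.

\begin{Lem}\label{env}
Let $G_1\times G_2$ act semialgebraically on a set $T$. Suppose that every stabilizer $I$ meets $G_1\times1$ and $1\times G_2$ in amenable groups, and that $\dim S(I^\circ)\leq d$. If $Z$ maps equivariantly to $\Prob(T)$, then some measure preserving extension of $Z$ is a countable disjoint union of invariant sets, each with a Levi datum of dimension at most $d$.
\end{Lem}
\begin{proof}
After passing to an extension, $Z$ maps to $T$. Let $I_1,I_2$ be the projections of $I^\circ$. By assumption they induce isomorphisms $S(I^\circ)\cong S(I_i)$. By the Borel--Tits theorem \cite{BT}, $I_i$ lies in a parabolic subgroup of $G_i$ whose unipotent radical $N_i$ contains that of $I_i$. Put $H_i=I_iN_i$. Then $S(H_i)=S(I_i)$, and $I^\circ$ lies in the corresponding group $H$.

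Each $H_i$ is the product of $N_i$ and a connected reductive subgroup, so there are only countably many conjugacy classes of such $H_i$. As $\operatorname{Out}(S)$ is finite, the same holds for $H$. Fix a list of representatives. For each $t$ in a transversal of $T$, choose the first $H$ in the list, and semialgebraically an element $g$, such that $\Stab(t)^\circ\subset gHg^{-1}$. The uniform measure on the finite set $\Stab(t)gH/H$ is invariant under $\Stab(t)$. Translating these measures gives equivariant maps to the spaces $\Prob((G_1\times G_2)/H)$. A second extension finishes the proof.
\end{proof}

\begin{Lem}\label{init}
Every boundary space has a measure preserving extension which is a countable disjoint union of invariant sets with Levi data.
\end{Lem}
\begin{proof}
Send $x\in G$ to the graph of $\Ad x$ in the Grassmannian of $\mathfrak g\oplus\mathfrak g$, and let $T$ be the closure of the image. The map $E$ gives an equivariant map $Z\to\Prob(T)$. By the Cartan decomposition, every point of $T$ is a $G\times G$-translate of
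\[
\{(l+n,\,l+n^-):l\in\mathfrak l,\ n\in\mathfrak n,\ n^-\in\mathfrak n^-\}
\]
for opposite parabolic subalgebras $\mathfrak l+\mathfrak n$ and $\mathfrak l+\mathfrak n^-$, possibly equal to $\mathfrak g$. If $(g,e)$ fixes this subspace, then $g$ normalizes $\mathfrak l+\mathfrak n$ and acts trivially on $(\mathfrak l+\mathfrak n)/\mathfrak n$. Such $g$ form a virtually solvable group. The same holds for $(e,g)$, so Lemma \ref{env} applies.
\end{proof}

\begin{Lem}\label{gen}
Let $p\geq4$. Suppose that $\AO_p$ holds for all boundary spaces of all pairs of rational subgroups of total dimension less than $\dim G_1+\dim G_2$. Let $Z$ be a boundary space with a Levi datum. Then $Z$ is the disjoint union of an invariant set which satisfies $\AO_p$ and an invariant set on which the datum is generic.
\end{Lem}
\begin{proof}
By exhaustion, it suffices to find a non-null invariant subset satisfying $\AO_p$ when the datum is not generic. In that case some proper Zariski closed set $\mathbf V\subset\mathbf G_1\times\mathbf G_2$, invariant under right multiplication by $H$, has a preimage $Z'\subset Z$ of positive measure. Choose $\mathbf V$ minimal, and let $\Lambda'$ be its stabilizer in $\Lambda$. By minimality $\gamma Z'\cap Z'$ is null for $\gamma\notin\Lambda'$. So the Koopman representation on $\Lambda Z'$ is induced from $\Lambda'$. For $\xi\in L^2(Z')_+$, the matrix $F_\xi$ is supported on $\Lambda'$. We apply Lemma \ref{sub}.

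In case (i) the induced representation is tempered. In case (ii), $F_\xi$ has at most one nonzero entry in each row and column. Hence $\|F^R_\xi\|_4^4$ is the sum of the fourth powers of the entries. By Lemma \ref{sq} this is at most $D(R)^4\|\xi\|^8$, and Lemma \ref{sch} gives $\AO_4$.

In case (iii), $Z'$ is a boundary space for $\Gamma_1'\times\Gamma_2'$, and as such it satisfies $\AO_p$. Let $\xi'$ be the sum of the translates of $\xi$ by representatives of the cosets of $\Gamma_1'\times\Gamma_2'$ in $\Lambda'$. On each coset, $F_\xi$ is dominated by a translate of $F_{\xi'}|_{\Gamma_1'\times\Gamma_2'}$. So Lemma \ref{sch} gives $\AO_p$.
\end{proof}

\subsection{Fusion of a generic datum}

We need a second measure of complexity. Write $S=\prod_{i\in I}S_i$ with $S_i$ simple, put $S_J=\prod_{i\in J}S_i$, and let $P_S$ be a minimal parabolic subgroup of $S$. Given a Levi datum for $Z$, let $\cJ(Z)$ be the family of all $J\subset I$ for which there is an equivariant map
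\begin{equation}\label{J}
Z\times S_J\to\Prob(S/P_S).
\end{equation}
Here $S_J$ carries the Haar measure class, and $\Lambda$ acts on $S_J$ and on $S/P_S$ by left multiplication by $c_1$. We always have $I\in\cJ(Z)$, and $\cJ(Z)$ can only grow when $Z$ is replaced by an invariant subset.

Let $Z_l$ be the $\Gamma_1$-space with $L^\infty(Z_l)=L^\infty(Z)^{\Gamma_2}$. The coordinate $u$ factors through $Z_l$. Since $c_1$ does not involve $\Gamma_2$, any map \eqref{J} factors through $Z_l\times S_J$.

\begin{Pro}\label{step}
Let $Z$ have a generic Levi datum with group $S$. Then the $\Gamma_1\times\Gamma_1$-space $W=(Z^\sharp)^\sharp$ is a finite disjoint union of invariant sets $W'$, each of one of the following kinds.
\begin{itemize}
\item[\rm(1)] A measure preserving extension of $W'$ is a countable disjoint union of invariant sets with Levi data of dimension less than $\dim S$.
\item[\rm(2)] $W'$ has a Levi datum with group $S$ such that $\cJ(W')\supsetneq\cJ(Z)$.
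\item[\rm(3)] $W'$ satisfies $\AO_2$.
\end{itemize}
\end{Pro}
\begin{proof}
The space $W$ is the quotient of $Z^4$ by three middle groups. One copy of $\Gamma_2$ acts on $(z_1,z_2)$, a copy of $\Gamma_1$ acts on $(z_2,z_3)$, and another copy of $\Gamma_2$ acts on $(z_3,z_4)$. The two outer copies of $\Gamma_1$ act on $z_1$ and $z_4$. Let $(u_j,v_j,x_j)\in X$ be the image of $z_j$. The product measure on $X^4$ is generic.

\medskip\noindent\textit{Step 1: composing the isomorphisms.}
For $u,u'\in G_i/H_i$ consider the homomorphism $\Stab(u)\cap\Stab(u')\to S_u$. The rank of its differential is constant off a semialgebraic set of smaller dimension.

Suppose that for $i=1$ or $i=2$ it is generically not onto. The space $W$ maps equivariantly to the set of orbits of $G_2\times G_1\times G_2$ on the generic part of $X^4$. Consider the stabilizer of a generic point of $X^4$ in $G_1\times G_2\times G_1\times G_2\times G_1$. Its projection to any one coordinate has amenable kernel, because this holds for $H$. One of its middle projections maps with amenable kernel into a proper subgroup of $S$. So the outer stabilizers satisfy the hypothesis of Lemma \ref{env} with $d<\dim S$, and $W$ is of kind (1).

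We may therefore assume that the homomorphism is generically onto for both $i$. By symmetry the homomorphism to $S_{u'}$ is also onto. Both kernels are amenable and $S$ has no nontrivial amenable normal subgroup, so the kernels coincide. We obtain isomorphisms $w(u,u')\colon S_{u'}\to S_u$ which depend equivariantly and semialgebraically on the generic pair $(u,u')$. The composite
\[
x_1\,w(v_1,v_2)\,x_2^{-1}\,w(u_2,u_3)\,x_3\,w(v_3,v_4)\,x_4^{-1}\colon S_{u_4}\to S_{u_1}
\]
is invariant under the middle groups, so it is a function on $W$. Write it as $x\sigma$, where $x\in S$ and $\sigma$ lies in a finite set of representatives of $\operatorname{Out}(S)$. The level sets $W_\sigma$ of $\sigma$ are invariant. On $W_\sigma$ we get a Levi datum with group $S$ and cocycles $c_1(g,u_1)$ and $\sigma(c_1(k,u_4))$, for $(g,k)\in\Gamma_1\times\Gamma_1$.

Put $\Omega=Z_l\times Z_l$. It is a factor of $W$ through $(z_1,z_4)$, and both cocycles are defined on it. For fixed $z_1,z_3,z_4$, the composite above is a submersive semialgebraic function of $(u_2,v_2,x_2)$, as one sees by varying $x_2$ alone. It follows that
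\begin{equation}\label{cg}
\text{on $W_\sigma$, the conditional law of $x$ given $b\in\Omega$ is generic.}
\end{equation}

\medskip\noindent\textit{Step 2: the two ends.}
Write $\cJ=\cJ(Z)$. The first copy of $Z_l$ shows that $\cJ\subset\cJ(W_\sigma)$. The second copy gives maps as in \eqref{J} for the second cocycle and for all sets in $\sigma\cJ$. The coordinate $x$ conjugates one cocycle to the other, so $\sigma\cJ\subset\cJ(W_\sigma)$. If $\sigma\cJ\neq\cJ$, then $W_\sigma$ is of kind (2).

Assume now that $\sigma\cJ=\cJ$, and choose a minimal $J\in\cJ$. Let $\Gamma_1\times\Gamma_1$ act on $\Omega\times S_J\times S_J$ by left multiplication by the two cocycles. Using \eqref{J} at both ends, this space maps equivariantly to $\Prob(G_1/P'\times G_1/P')$, where $P'=\pi_1^{-1}(P_S)$ is amenable. So its Koopman representation is tempered.

By the Plancherel theorem, the left-right representation of $S_J\times S_J$ on $L^2(S_J)$ is weakly contained in the regular representation. Inducing through a cocycle preserves weak containment. Therefore
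\begin{equation}\label{temp}
\text{$\Omega\times S_J$, with Haar measure and the left-right action, satisfies $\AO_2$.}
\end{equation}

Number the elements of $J$ as $1,\dots,r$. For $1\leq j\leq r+1$ let $Y^j=\Omega\times S_j\times\dots\times S_r$, equipped with the law of $(b,x^j,\dots,x^r)$, where $x^i$ is the component of $x$ in $S_i$. This is a factor of $W_\sigma$. For $j\leq r$, apply Theorem \ref{tri} to $Y^j$, with base $Y^{j+1}$ and fiber $S_j$. The preimages of the resulting invariant sets partition $W_\sigma$ into finitely many pieces. We examine them in turn.

\medskip\noindent\textit{Step 3: pieces lying over some $Y^j_r$.}
Consider the bundle of proper nonzero subspaces of the $j$-th simple factor of $\operatorname{Lie}(S_{u_1})$, over the homogeneous space of the new datum. The piece maps equivariantly to the probability measures on this bundle. The adjoint representation of $S_j$ is irreducible, so each stabilizer maps with amenable kernel into a proper subgroup of $S$. By Lemma \ref{env} the piece is of kind (1).

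\medskip\noindent\textit{Step 4: pieces lying over some $Y^j_a$.}
Let $W'$ be such a piece. By \eqref{cg} we have $j<r$. We show that $J\setminus\{j\}\in\cJ(W')$. Since $J$ is minimal in $\cJ$, this implies that $W'$ is of kind (2).

Put $K=\{j+1,\dots,r\}$ and write $x^K$ for the component in $S_K$. Modulo a null set, $Y^j_a$ is a countable disjoint union of Borel sheets, each of which projects injectively to $Y^{j+1}$. Fix a right invariant Riemannian metric on $S_K$. Given $w\in W'$, $s\in S_{J\setminus\{j\}}$ and $\varepsilon>0$, choose a random point $y$ of $Y^j$ from the conditional measure over $b$, restricted to the sheet of $w$ and to the set
\[
d\big((s^K)^{-1}y^K,(s^K)^{-1}x^K\big)<\varepsilon .
\]
Let $\vartheta_\varepsilon(w,s)$ be the law of $y^j(x^j)^{-1}\in S_j$. It is generic by \eqref{cg}.

The group action carries these balls to each other. For fixed $\gamma$, apply differentiation on each sheet, both to the Radon--Nikodym derivative of $\gamma$ and to the set of points sent into a given sheet. We find that for almost every $(w,s)$, the total variation distance between $\vartheta_\varepsilon(\gamma(w,s))$ and the conjugate of $\vartheta_\varepsilon(w,s)$ by $c_1$ tends to $0$.

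Put $k=(\dim S_j)^2$. The adjoint images of $k$ independent samples of a generic measure almost surely have the same linear span as $\Ad S_j$. On the set of such $k$-tuples, $S_j$ acts freely by conjugation. So there is a Borel map $\tau$ from this set to $S_j$ which carries conjugation to left multiplication. Let $\rho_\varepsilon(w,s)$ be the right convolution of $\tau_*(\vartheta_\varepsilon(w,s)^{\otimes k})$ with a fixed absolutely continuous probability measure. It is absolutely continuous, and it is asymptotically equivariant in total variation. If $\Psi\colon W'\times S_J\to\Prob(S/P_S)$ is a map as in \eqref{J}, then any weak$^*$ limit as $\varepsilon\to0$ of
\[
(w,s)\longmapsto\int_{S_j}\Psi(w,s,t)\,d\rho_\varepsilon(w,s)(t)
\]
is equivariant. Thus $J\setminus\{j\}\in\cJ(W')$.

\medskip\noindent\textit{Step 5: the piece $W'$ lying over all $Y^j_f$.}
Let $Y^j_0\subset Y^j$ be the set of points lying over $Y^i_f$ for all $i\geq j$. Put $Z^j=Y^j_0\times S_1\times\dots\times S_{j-1}$, with Haar measure and the left-right action on the added factors. Adding these factors does not change the conditional measures along $S_j$. So Lemma \ref{flat} gives $\|\pi_{Z^j}(f)\|\leq\|\pi_{Z^{j+1}}(f)\|$ for $f\geq0$. Now $Z^1$ is a factor of $W'$, and $Z^{r+1}$ is contained in the space of \eqref{temp}. Hence $\|\pi_{W'}(f)\|\leq\|\lambda(f)\|$ for $f\geq0$. By \eqref{pos}, $W'$ is of kind (3).
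\end{proof}

\begin{Thm}\label{main}
There is an even integer $p$ such that every boundary space of $\Gamma\times\Gamma$ satisfies $\AO_p$.
\end{Thm}
\begin{proof}
We prove by induction on $n$ that one exponent works for all pairs of rational subgroups with $\dim G_1+\dim G_2\leq n$. The case $n=0$ is trivial. Let the total dimension be $n$. If $\dim G_1\neq\dim G_2$, we may assume that $\dim G_1<\dim G_2$. Then the induction hypothesis applies to $Z^\sharp$, and Proposition \ref{fus} applies to $Z$.

Suppose that $\dim G_1=\dim G_2$. By Lemma \ref{init} it suffices to treat boundary spaces with a Levi datum. We argue by induction on $\dim S$ and, for fixed $\dim S$, by downward induction on the cardinality of $\cJ(Z)$. The case $\dim S=0$ has been noted. By Lemma \ref{gen} we may assume that the datum is generic. The space $(Z^\sharp)^\sharp$ is a boundary space for the pair $(G_1,G_1)$, again of total dimension $n$. Its pieces in Proposition \ref{step} are tempered or are covered by the inner induction. So it satisfies $\AO_p$ for an exponent $p$ supplied by the earlier stages, and $Z$ satisfies $\AO_{4p}$ by Proposition \ref{fus}.

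The number of stages is bounded in terms of $\dim G$. So the exponent stays bounded.
\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{pfB}

We must find $p$ such that
\begin{equation}\label{ess}
\Big\|\sum_{g,h}f(g,h)\lambda(g)\rho(h)\Big\|_{\rm ess}\leq N_p(f)\qquad(f\in\mathbb C[\Gamma\times\Gamma]).
\end{equation}
The theorem then follows by norm approximation, with $\theta=2/p$.

First let $\Gamma$ be arithmetic and torsion free, as in the previous sections. Let $(\xi_n)$ be a weakly null sequence of unit vectors in $\ell^2\Gamma$ and take limits along a free ultrafilter. Put $F(g,h)=\lim\langle\lambda(g)\rho(h)\xi_n,\xi_n\rangle$. The limit of $|\xi_n|^2$ is a probability measure $\mu$ on $\beta\Gamma\setminus\Gamma$. Affinity is an infimum over finite clopen partitions, so
\[
|F(\gamma)|\leq\langle\sqrt{\gamma\mu},\sqrt\mu\rangle\qquad(\gamma\in\Gamma\times\Gamma).
\]
Let $\nu$ be a convex combination of all translates of $\mu$, with positive coefficients. The functions $d\gamma\mu/d\nu$ generate an invariant countably generated $\sigma$-algebra, which defines a $\Gamma\times\Gamma$-space $Z$. The Radon--Nikodym derivatives of $\nu$ are measurable for it, so the conditional expectation onto $L^\infty(Z)$ is equivariant. Thus $Z$ is a boundary space, and $|F|\leq F_{\sqrt\mu}$. By Theorem \ref{main} and Lemma \ref{sch}, the cyclic representation defined by $F$ satisfies $\AO_p$. Taking the supremum over all sequences $(\xi_n)$ gives \eqref{ess}.

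Next, \eqref{ess} passes from a normal subgroup $\Gamma_0$ of finite index to $\Gamma$. Indeed, as a representation of $\Gamma_0\times\Gamma_0$, the space $\ell^2\Gamma$ is a finite sum of copies of $\ell^2\Gamma_0$ twisted by automorphisms in the second variable. Such twists preserve $N_p$. Splitting $f$ along the cosets of $\Gamma_0\times\Gamma_0$ gives \eqref{ess} up to a constant factor. Applying this to the powers of $f^**f$ removes the constant.

Finally, let $\Gamma$ be an infinite lattice as in the theorem. By Selberg's lemma, a subgroup of finite index is a torsion free cocompact lattice in a semisimple group with trivial center and no compact factors. This lattice is irreducible, since otherwise it would contain $\F_2\times\F_2$. In rank one it is hyperbolic, so it satisfies (AO) \cite[Section 5.3]{BO}. In higher rank, by Margulis' arithmeticity theorem \cite{Ma} and the compactness criterion \cite{Bo}, it has a subgroup of finite index of the type already treated.\qed

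\subsection{Proofs of Theorem \ref{A} and the Corollary}

If $\Gamma$ contains $\Z\times\F_2$, then the relative commutant of $L\Z$ contains $L\F_2$. So $L\Gamma$ is not solid.

Conversely, assume that there is no such subgroup. We adapt the argument of \cite{Oz}. Let $A\subset L\Gamma$ be diffuse and put $N=A'\cap L\Gamma$. Let $z\in N$ be a nonzero central projection and let $u_1,\dots,u_k$ be unitaries in $N$. Choose a weakly null sequence of unitaries $v_n\in A$ and put $\xi_n=v_nz/\|z\|_2$. These are weakly null unit vectors. They commute with $N$, and $\|y\xi_n\|_2$ and $\|\xi_ny\|_2$ are at most $\|y\|_2/\|z\|_2$ for all $y\in L\Gamma$.

The algebra $C^*_\lambda(\Gamma)$ is exact, hence locally reflexive \cite[Chapter 9]{BO}. So there are complete contractions $\psi$ from the span of the elements $u_iz$ into $C^*_\lambda(\Gamma)$ such that $a_i=\psi(u_iz)$ is arbitrarily close to $u_iz$ in $\|\cdot\|_2$. Testing on $(\xi_n)$ shows that $\|\sum_ia_iJa_iJ\|_{\rm ess}$ is then arbitrarily close to $k$. On the other hand,
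\[
\Big\|\sum_i a_i\otimes\overline{a_i}\Big\|_{\min}\leq\Big\|\sum_iu_iz\otimes\overline{u_iz}\Big\|_{\min}.
\]
Theorem \ref{B} therefore gives
\[
k\leq k^{1-\theta}\Big\|\sum_iu_iz\otimes\overline{u_iz}\Big\|_{\min}^\theta .
\]
So this last norm equals $k$ for all choices of $z$ and $u_i$. By Haagerup's criterion \cite[Lemma 2.2]{Ha}, $N$ is injective. This proves Theorem \ref{A}.

For the Corollary, note that a division algebra of odd degree $n$ over $\Q$ splits over $\R$. So $\Gamma$ is a cocompact lattice in $\SL_n(\R)$. It has property (T), and it is i.c.c.\ by the Borel density theorem. Since $n$ is prime, every noncentral element of the division algebra generates a maximal subfield, which is its own centralizer. Hence $\Gamma$ does not contain $\Z\times\F_2$, and Theorem \ref{A} applies.\qed

\begin{thebibliography}{MTY}\small
\bibitem[Ba]{Ba} M. Ba\v c\'ak, \textit{Convex analysis and optimization in Hadamard spaces}, De Gruyter, 2014.
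\bibitem[BR]{BR} J. Bassi and F. R\u adulescu, \textit{A mixing property for the action of $\SL(3,\Z)\times\SL(3,\Z)$ on the Stone--\v Cech boundary of $\SL(3,\Z)$}, arXiv:2111.13885.
\bibitem[BH]{BH} T. B\'enard and W. He, \textit{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint, 2024.
\bibitem[Bo]{Bo} A. Borel, \textit{Introduction aux groupes arithm\'etiques}, Hermann, 1969.
\bibitem[BT]{BT} A. Borel and J. Tits, \textit{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).
\bibitem[BIP]{BIP} R. Boutonnet, A. Ioana and J. Peterson, \textit{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
\bibitem[BO]{BO} N. Brown and N. Ozawa, \textit{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \textit{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
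\bibitem[vdD]{vdD} L. van den Dries, \textit{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.
\bibitem[DHI]{DHI} D. Drimbe, D. Hoff and A. Ioana, \textit{Prime $\rm II_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. 757 (2019).
\bibitem[EK]{EK} M. Einsiedler and A. Katok, \textit{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).
\bibitem[Fe]{Fe} H. Federer, \textit{Geometric measure theory}, Springer, 1969.
\bibitem[Ha]{Ha} U. Haagerup, \textit{Injectivity and decomposition of completely bounded maps}, Lecture Notes in Math. 1132, Springer, 1985.
\bibitem[Ho]{Ho} M. Hochman, \textit{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.
\bibitem[HR]{HR} M. Hochman and A. Rapaport, \textit{Hausdorff dimension of planar self-affine sets and measures with overlaps}, J. Eur. Math. Soc. 24 (2022).
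\bibitem[Ku]{Ku} G. Kuhn, \textit{Amenable actions and weak containment of certain representations of discrete groups}, Proc. Amer. Math. Soc. 122 (1994).
\bibitem[MTY]{MTY} Q. Ma, S. Tiwari and G. Yu, \textit{Decay rate and the Baum--Connes conjecture for high rank cocompact lattices}, arXiv:2612.24252.
\bibitem[Ma]{Ma} G. Margulis, \textit{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[MP]{MP} P. M\"orters and D. Preiss, \textit{Tangent measure distributions of fractal measures}, Math. Ann. 312 (1998).
\bibitem[Mu]{Mu} K. Murota, \textit{Discrete convex analysis}, SIAM, 2003.
\bibitem[OAI]{OAI} OpenAI, \textit{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint, 2026.
\bibitem[Oz]{Oz} N. Ozawa, \textit{Solid von Neumann algebras}, Acta Math. 192 (2004).
\bibitem[Sa]{Sa} H. Sako, \textit{The class $\mathcal S$ as an ME invariant}, Int. Math. Res. Not. (2009).
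\bibitem[Sk]{Sk} G. Skandalis, \textit{Une notion de nucl\'earit\'e en $K$-th\'eorie}, $K$-Theory 1 (1988).
\bibitem[Wa]{Wa} Y. Wang, \textit{Solid group von Neumann algebras beyond biexactness}, arXiv:2612.15272.
\bibitem[Zi]{Zi} R. Zimmer, \textit{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\end{thebibliography}
\end{document}
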